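# A proof of the Bläser–Eisenbud–Schreyer conjecture on Ulrich complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a form of degree $d\ge2$ over any field, and let $s$ be the codimension of its singular locus. We prove that the Ulrich complexity of $f$ is at least $2^{\lceil s/2\rceil-2}$. This is the conjecture of Bläser, Eisenbud and Schreyer, and the Ulrich case of the Buchweitz–Greuel–Schreyer conjecture. It was previously known for even $d$ in characteristic zero. For every $d\ge3$ we exceed the conjectured bound by a factor that tends to infinity with $s$, uniformly in $d$. As an application, the Ulrich complexity of the $n\times n$ permanent is at least $2^{n-2}$ for all $n\ge 2$, in characteristic different from two.

## 1. Introduction

Let $f\in\Bbbk[x_1,\dots,x_n]$ be a nonzero form of degree $d\ge2$. An *Ulrich factorization of rank $r\ge1$* of $f$ is a pair $(A,B)$ of $N\times N$ polynomial matrices such that the entries of $A$ are linear forms,
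$$AB=BA=f\cdot I,$$
and $\det A$ is a nonzero scalar multiple of $f^r$. Thus $N=rd$, and the entries of $B$ have degree $d-1$. The least possible $r$ is the *Ulrich complexity* $\operatorname{uc}(f)$ [BES]. If $f$ defines a smooth projective hypersurface of positive dimension, the sheaves $\operatorname{coker}A$ are exactly its Ulrich bundles of rank $r$ [Be].

Let $s=s(f)$ be the codimension in $\mathbb A^n$ of $\operatorname{Sing}f=V(f,\partial_1f,\dots,\partial_nf)$. In 1987, Buchweitz, Greuel and Schreyer conjectured an exponential lower bound for the ranks of nonfree maximal Cohen–Macaulay modules on hypersurfaces [BGS]. Its Ulrich case was singled out by Bläser, Eisenbud and Schreyer.

**Conjecture** ([BES, Conjecture 0.3]). $\operatorname{uc}(f)\ge2^{\lceil s/2\rceil-2}$.

For a smooth hypersurface of dimension $m$ we have $s=m+2$, so the bound is $2^{\lfloor(m-1)/2\rfloor}$. Spinor bundles on quadrics attain it.

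### Previous results

- Bläser, Eisenbud and Schreyer proved $\operatorname{uc}\ge\sqrt{m+2}-1$ for smooth hypersurfaces [BES, Theorem 3.1].
- Erman proved the graded Buchweitz–Greuel–Schreyer conjecture for generic forms of given degree and strength, where the number of variables is unrestricted [Er].
- Lopez, Raychaudhury and Takahashi proved linear bounds for smooth complex hypersurfaces, for example $\operatorname{uc}\ge m-1$ for odd $m\ge43$ [LRT].
- Dhillon, Ramanathan and Visscher proved that, in characteristic zero, the rank of every Ulrich bundle on a smooth hypersurface of degree $d$ and dimension $m$ is divisible by
$$\prod_{p\mid d,\ p\text{ prime}}p^{\lfloor c/(p-1)\rfloor},\qquad c=\lfloor(m-1)/2\rfloor\tag{1}$$
[DRV, Corollary 3.5].

The last result gives the conjecture for even $d$ in characteristic zero. For cubics, however, (1) is only $3^{\lfloor c/2\rfloor}$. It equals $1$ when all prime factors of $d$ exceed $c+1$. To our knowledge, the best previous bound valid for all smooth hypersurfaces of dimension $m$ was linear in $m$.

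### New results

The conjecture is trivial for $s\le2$. In the next two theorems, $\Bbbk$ is any field, $s\ge3$, and $c=\lceil s/2\rceil-2$.

**Theorem A.** *For every $d\ge2$, we have $\operatorname{uc}(f)\ge2^c$.*

We deduce this from a more precise inequality. Put
$$(a_1,a_2,a_3,a_4,\dots)=(d-1,\ d,\ 2d-1,\ 2d,\ \dots),$$
so that $a_{2k-1}=kd-1$ and $a_{2k}=kd$. Define
$$\beta_c(d)=\frac2d\left(\prod_{k=1}^c\frac{k+1/2}{k+1/d}\right)\sum_{i=0}^{d-2}\ \prod_{l=1}^{2c+1}\Big(1-\frac i{a_l}\Big).\tag{2}$$

**Theorem B.** *We have $\operatorname{uc}(f)^2\ge4^c\beta_c(d)$. In particular,*
$$\operatorname{uc}(f)\ \ge\ 2^c\cdot\frac{(1+2c/3)^{\frac14-\frac1{2d}}}{\sqrt{3+3\ln(c+1)}}.\tag{3}$$
*If $d\ge3$ and $c\ge8$, then $\operatorname{uc}(f)>2^c$.*

Since $\beta_c(2)=1$, the first inequality is sharp for quadrics. For $d\ge3$, the last factor in (3) tends to infinity with $c$, uniformly in $d$.

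Ravindra and Tripathi conjectured a bound twice as large for general hypersurfaces of high degree [RT]. For Ulrich bundles in large dimension, we obtain it without any generality assumption.

**Corollary C.** *Let $E$ be an Ulrich bundle on a smooth hypersurface of dimension $m\ge1$ and degree $d\ge2$. Then $\operatorname{rank}E\ge2^{\lfloor(m-1)/2\rfloor}$. Moreover, $\operatorname{rank}E\ge2^{\lfloor(m+1)/2\rfloor}$ in each of the following cases:*

1. *$d\ge3$ and $m\ge m_0$, where $m_0$ is an absolute constant;*
2. *$d\ge4$ is even, $m\ge17$, and $\operatorname{char}\Bbbk=0$.*

Ulrich complexity was introduced in [BES] with a view to proving that it grows exponentially for the permanent. Xie has shown that $s(\operatorname{per}_n)=2n$ for $n\ge2$ and $\operatorname{char}\Bbbk\ne2$ [X, Corollary 1.2]. Combined with Theorems A and B, this gives the following.

**Corollary D.** *If $\operatorname{char}\Bbbk\ne2$, then $\operatorname{uc}(\operatorname{per}_n)\ge2^{n-2}$ for all $n\ge2$, and*
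$$\operatorname{uc}(\operatorname{per}_n)=\Omega\big(2^n\,n^{1/4}/\sqrt{\log n}\big).$$

For even $n$ in characteristic zero, the first inequality also follows from [DRV] and [X]. Theorems A and B use neither of these papers.

We do not prove the Buchweitz–Greuel–Schreyer conjecture for arbitrary maximal Cohen–Macaulay modules. Section 7 gives a partial result beyond the Ulrich case.

### Method

The starting point is an idea of Kustin, Striuli and Vraciu [KSV]. They use a matrix factorization to build an auxiliary two-periodic totally acyclic complex over an Artinian ring. Its graded strands are finite exact sequences, and counting dimensions forces divisibility of the Hilbert series by $1+t+\dots+t^{D-1}$, where $D$ is the total degree of one period.

Our auxiliary complex is the periodic complex of $(A^T,B^T)$, tensored with $E=\operatorname{coker}A$ and pushed forward to projective space. It resolves the pushforward of $\mathcal End(E)$. The same periodic count, together with duality, determines all Euler characteristics of this bundle. It amounts to dividing by $1+t+\dots+t^{d-1}$. (This quotient also appears in the Chern character computations of [LRT] and [DRV].)

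In place of a graded strand, we take cohomology after tensoring with a line bundle on $(\mathbb P^1)^m$. This is the Eisenbud–Schreyer construction of supernatural bundles [ES]; see [EE] for its use with infinite complexes. We choose the line bundle so that the Euler characteristic counts global sections. Scalar endomorphisms already supply many sections, and comparing the two counts bounds $r^2$ from below. The cohomology of $\mathcal End(E)$ was used to study rank two bundles on hypersurfaces in [MRR].

## 2. A periodic resolution of the endomorphism bundle

Fix an Ulrich factorization $(A,B)$ of rank $r$. We may assume that $\Bbbk$ is algebraically closed. In Sections 2–4, put $m=2c+1$.

**Reduction to a linear section.** At a smooth point of the projective hypersurface $V(f)$, the sheaf $\operatorname{coker}A$ is killed by $f$ and has projective dimension at most one over the ambient local ring. It is therefore maximal Cohen–Macaulay over the regular local ring of the hypersurface, and hence free. Its rank is the order of vanishing of $\det A$ along the hypersurface, which is $r$.

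Since $m+2\le s$, a general linear subspace $\mathbb P^{m+1}$ misses the projectivization of $\operatorname{Sing}f$ and is not contained in $V(f)$. Restrict $f$, $A$ and $B$ to it. We obtain a hypersurface $X\subset\mathbb P^{m+1}$ of degree $d$ on which
$$E=\operatorname{coker}\big(A:\mathcal O_X(-1)^N\to\mathcal O_X^N\big)$$
is locally free of rank $r$. We will not need smoothness of $X$.

Choose coordinates $y_0,\dots,y_m,u$ with $(0:\dots:0:1)\notin X$. Projection from this point is a finite flat map $\pi:X\to\mathbb P^m$. The coefficient of $u^d$ in $f$ is nonzero, so the coefficient of $u$ in $A$ is an invertible constant matrix. Hence the graded module $\operatorname{coker}A$ is free over $\Bbbk[y_0,\dots,y_m]$ on its $N$ generators. Thus
$$\pi_*E\cong\mathcal O^N,\qquad\pi_*\mathcal O_X\cong\bigoplus_{i=0}^{d-1}\mathcal O(-i).\tag{4}$$
Let $\mathcal G=\pi_*\mathcal End(E)$. It is a vector bundle on $\mathbb P^m$.

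**Lemma 1.**

(a) *There is an exact sequence*
$$\cdots\to\mathcal O(-a_3)^{N^2}\to\mathcal O(-a_2)^{N^2}\to\mathcal O(-a_1)^{N^2}\to\mathcal G\to0,$$
*in which the kernel of $\mathcal O(-a_2)^{N^2}\to\mathcal O(-a_1)^{N^2}$ is $\mathcal G(-d)$.*

(b) *$\mathcal G\cong\mathcal G^\vee(1-d)$.*

(c) *$\bigoplus_{i=0}^{d-1}\mathcal O(-i)$ is a subbundle of $\mathcal G$.*

*Proof.* (a) The pair $(A^T,B^T)$ is a matrix factorization of the nonzerodivisor $f$. Its periodic complex
$$\cdots\xrightarrow{B^T}\mathcal O_X(-d)^N\xrightarrow{A^T}\mathcal O_X(1-d)^N\xrightarrow{B^T}\mathcal O_X^N\xrightarrow{A^T}\mathcal O_X(1)^N\to\cdots$$
is therefore exact [Ei]. The kernel of $A^T$ on $\mathcal O_X^N$ is $E^\vee$, and its kernel on $\mathcal O_X(-d)^N$ is $E^\vee(-d)$. So $E^\vee$ has a resolution whose $l$-th term is $\mathcal O_X(-a_l)^N$. Tensor it with the locally free sheaf $E$, apply the exact functor $\pi_*$, and use (4).

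(b) Put $\mathcal A=\pi_*\mathcal O_X$. Let $\tau:\mathcal A\to\mathcal O(1-d)$ extract the coefficient of $u^{d-1}$ in the basis $1,u,\dots,u^{d-1}$. The pairing $(\alpha,\alpha')\mapsto\tau(\alpha\alpha')$ is perfect, since its matrix is anti-triangular with ones on the antidiagonal. Hence
$$\mathcal Hom_{\mathcal A}(\mathcal G,\mathcal A)\cong\mathcal G^\vee(1-d).$$
The left side is $\mathcal G$, because $E\otimes E^\vee$ is self-dual.

(c) The identity endomorphism is nonzero in every fibre of $\mathcal End(E)$. So $\mathcal O_X\to\mathcal End(E)$ is injective with locally free cokernel. Apply $\pi_*$. ∎

## 3. A vanishing statement

Put
$$P(t)=\prod_{l=1}^m(t+a_l).$$
Let $Y=(\mathbb P^1)^m$. Multiplication of $m$ binary linear forms gives a map $\rho:Y\to\mathbb P^m$ with $\rho^*\mathcal O(1)=\mathcal O(1,\dots,1)$. Set
$$L=\mathcal O(a_1-1,\dots,a_m-1),\qquad L(t)=L\otimes\rho^*\mathcal O(t).$$
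The Künneth formula gives three facts:

- $\chi(L(t))=P(t)$ for all $t\in\mathbb Z$;
- $h^0(L(t))=P(t)$ for $t\ge1-d$;
- $L(-a_l)$ has no cohomology for $1\le l\le m$, since its $l$-th factor is $\mathcal O_{\mathbb P^1}(-1)$.

**Lemma 2.** $\displaystyle\chi(Y,\rho^*\mathcal G\otimes L)\ge\sum_{i=0}^{d-2}P(-i)$.

*Proof.* Break the resolution in Lemma 1(a) into short exact sequences of vector bundles
$$0\to\mathcal K_l\to\mathcal O(-a_l)^{N^2}\to\mathcal K_{l-1}\to0,\qquad\mathcal K_0=\mathcal G.$$
They remain exact after pulling back to $Y$ and tensoring with $L$. For $l\le m$, the middle term then has no cohomology. Thus, for $q>0$,
$$H^q(Y,\rho^*\mathcal G\otimes L)\cong H^{q+m}(Y,\rho^*\mathcal K_m\otimes L)=0,$$
because $\dim Y=m$. By Lemma 1(c),
$$\chi(\rho^*\mathcal G\otimes L)=h^0(\rho^*\mathcal G\otimes L)\ge\sum_{i=0}^{d-1}h^0(L(-i))=\sum_{i=0}^{d-1}P(-i).$$
Finally, $P(1-d)=0$. ∎

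## 4. The Euler characteristic

The operator $Q(t)\mapsto Q(t+d)-Q(t)$ on $\mathbb Q[t]$ is surjective, and its kernel consists of the constants. So there is a unique linear functional $\lambda$ on $\mathbb Q[t]$ with
$$\lambda\big(Q(t+d)-Q(t)\big)=Q(1)-Q(0)\qquad\text{for all }Q.\tag{5}$$

This functional is invariant under the substitution $t\mapsto1-d-t$. Indeed, suppose $R(t)=Q(t+d)-Q(t)$, and put $\tilde Q(t)=-Q(1-t)$. Then $R(1-d-t)=\tilde Q(t+d)-\tilde Q(t)$ and $\tilde Q(1)-\tilde Q(0)=Q(1)-Q(0)$.

**Lemma 3.** $\chi(Y,\rho^*\mathcal G\otimes L)=N^2\lambda(P)$.

*Proof.* We have $K_0(\mathbb P^m)=\mathbb Z[\xi^{\pm1}]/(1-\xi)^{m+1}$, where $\xi=[\mathcal O(1)]$. The $(m+1)$-st finite difference kills polynomials of degree at most $m$. Hence the rule $\langle\mathcal O(j),R\rangle=R(j)$ defines a pairing between $K_0(\mathbb P^m)$ and such polynomials.

For every vector bundle $\mathcal V$ on $\mathbb P^m$,
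$$\langle\mathcal V(j),R\rangle=\langle\mathcal V,R(t+j)\rangle,\qquad\langle\mathcal V^\vee,R\rangle=\langle\mathcal V,R(-t)\rangle,\qquad\chi(\rho^*\mathcal V\otimes L)=\langle\mathcal V,P\rangle.$$
Each identity is additive in $\mathcal V$ and clear for line bundles.

Put $\Lambda(R)=\langle\mathcal G,R\rangle$. Twisting Lemma 1(a) by $d$ gives
$$0\to\mathcal G\to\mathcal O^{N^2}\to\mathcal O(1)^{N^2}\to\mathcal G(d)\to0.$$
Therefore $\Lambda(Q(t+d)-Q(t))=N^2(Q(1)-Q(0))$ whenever $\deg Q\le m$. This shows that $\Lambda=N^2\lambda$ on polynomials of degree at most $m-1$.

By Lemma 1(b), $\Lambda$ is also invariant under $t\mapsto1-d-t$. Since $m$ is odd, this substitution negates $(t+\frac{d-1}2)^m$. Both $\Lambda$ and $\lambda$ therefore vanish on that polynomial. Hence $\Lambda=N^2\lambda$ in degree $m$ as well. ∎

**Lemma 4.** *For $p,q\ge0$, let $R_{p,q}(t)=\prod_{k=1}^p(t+kd)\prod_{k=1}^q(t+kd-1)$. Then*
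$$\lambda(R_{p,q})=\frac{p!\,q!}{d\,(p+q+1)!}\prod_{k=1}^p(kd+1)\prod_{k=1}^q(kd-1).$$

*Proof.* For $q=0$, apply (5) to $Q=\prod_{k=0}^p(t+kd)$, for which $Q(t+d)-Q(t)=(p+1)d\,R_{p,0}$.

In general,
$$R_{p,q+1}=R_{p+1,q}-\big((p-q)d+1\big)R_{p,q}.$$
The claimed values satisfy the same recurrence, because
$$(q+1)\big((q+1)d-1\big)=(p+1)\big((p+1)d+1\big)-(p+q+2)\big((p-q)d+1\big).$$
Induction on $q$ finishes the proof. ∎

Now $P=R_{c,c+1}$, and $(2c+2)!/(c+1)!=2\cdot4^c\prod_{k=1}^c(k+\frac12)$. So Lemma 4 gives
$$\frac{\lambda(P)}{P(0)}=\frac1{2d\cdot4^c}\prod_{k=1}^c\frac{k+1/d}{k+1/2}.$$
Lemmas 2 and 3 say that $r^2d^2\lambda(P)\ge\sum_{i=0}^{d-2}P(-i)$. Dividing by $d^2\lambda(P)>0$, we obtain the main inequality
$$\boxed{\,r^2\ge4^c\beta_c(d).\,}\tag{6}$$

## 5. Estimates for $\beta_c(d)$

The remaining argument is elementary. Write $\beta_c=\beta_c(d)$, $\varepsilon=1/d$ and $\delta=1-2\varepsilon$.

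**Proposition 5.** *For all $c\ge0$ and $d\ge2$,*
$$\beta_c\ge\frac{(1+2c/3)^{1/2-\varepsilon}}{3+3\ln(c+1)}.$$

*Proof.* By Bernoulli's inequality,
$$\prod_{k=1}^c\frac{k+1/2}{k+\varepsilon}\ge\prod_{k=1}^c\Big(1+\frac1{k+\varepsilon}\Big)^{1/2-\varepsilon}=\Big(1+\frac c{1+\varepsilon}\Big)^{1/2-\varepsilon}\ge(1+2c/3)^{1/2-\varepsilon}.$$

Let $H=\sum_{l=1}^{2c+1}1/a_l$. Since $kd-1\ge kd/2$, we have $H\le\frac3d(1+\ln(c+1))$. Also $1/H\le d-1$. The $i$-th summand in (2) is at least $\max(0,1-iH)$. The sum in (2) is therefore at least
$$\int_0^{1/H}(1-tH)\,dt=\frac1{2H}.$$
Multiplying these estimates gives the result. ∎

For small $c$, the number $\beta_c$ can be slightly less than $1$. Since $r$ is an integer, the following suffices.

**Proposition 6.** *For all $c\ge0$ and $d\ge2$, we have $\beta_c>(1-2^{-c})^2$. If $d\ge3$ and $c\ge8$, then $\beta_c>1$.*

Since $\beta_c(2)=1$, assume $d\ge3$ for the rest of this section. We use indices $i$ and $j$ related by $i+j=d-1$. Put
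$$g_k(j)=\prod_{l=1}^{2k+1}(a_l-i)=\prod_{l=0}^k(j+ld)\prod_{l=0}^{k-1}(j+1+ld).$$
Let $\mathbf E_k$ denote the average over $1\le j\le d-1$ with weights $g_k(j)$. From (2),
$$\frac{\beta_{k+1}}{\beta_k}=\frac{k+3/2}{k+1+\varepsilon}\ \mathbf E_k\!\left[\Big(1-\frac{i/d}{k+1}\Big)\Big(1-\frac{i/d}{k+2-\varepsilon}\Big)\right].\tag{7}$$

**Lemma 7.** $\beta_3\ge1-\delta/13$.

*Proof.* Write $(j)_p=j(j+1)\cdots(j+p-1)$ and $D=d-2$. Repeated use of $(j)_p(j+b)=(j)_{p+1}+(b-p)(j)_p$ gives
$$\begin{aligned}g_3(j)={}&(j)_7+9D\,(j)_6+D(31D+13)\,(j)_5+D(3D+2)(17D+11)\,(j)_4\\&+10D(D+1)^2(4D+3)\,(j)_3+2D(D+1)^2(2D+3)(3D+4)\,(j)_2.\end{aligned}$$
Since $\sum_{j=1}^{d-1}(j)_p=(d-1)_{p+1}/(p+1)$, we obtain
$$\sum_{j=1}^{d-1}g_3(j)=\frac{d(d^2-1)\,U}{840},\qquad U=25853d^5-3392d^4-9049d^3+976d^2+548d-32.$$
Substituting in (2) gives
$$\beta_3=U/V,\qquad V=192(4d^2-1)(9d^2-1)(4d-1).$$
Now $1-\delta/13=(12d+2)/(13d)$, and
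$$13d\,U-(12d+2)V=(d-2)\big[(4313d-7822)d^4+351d^3+(3406d^2-272d-192)\big].$$
Each of the three terms in square brackets is positive for $d\ge2$. ∎

**Lemma 8.** *For $k\ge3$,*
$$\mathbf E_k[i/d]\le\frac{\delta}{4+\frac{23}{20}(1+2\varepsilon)}.$$

*Proof.* Write $g_k(j)=j(j+1)h(j)$. The polynomial $h$ is a product of positive increasing linear factors. Among them are $j+d$, $j+d+1$, $j+2d$, $j+2d+1$ and $j+3d$. So for $1\le j\le d-1$,
$$\frac{h(j+1)}{h(j)}-1\ge\frac1d\Big(\frac12+\frac12+\frac13+\frac13+\frac14\Big)=\frac{23}{12d}.$$

Let $F(j)=j(j+1)(j+2)(d-1-j)$. Then $F(0)=F(d-1)=0$, and
$$F(j-1)-F(j)=j(j+1)(d-2-4i).$$
Summation by parts, with all sums over $1\le j\le d-1$, gives
$$\sum g_k(j)(d-2-4i)=\sum F(j)\big(h(j+1)-h(j)\big)\ge\frac{23}{12d}\sum g_k(j)\,i\,(j+2).\tag{8}$$

The mean of $j+2$ for the weights $j(j+1)i$ is
$$\frac{6\binom{d+2}5}{2\binom{d+1}4}=\frac{3(d+2)}5.$$
Both $h(j)$ and $j+2$ are increasing. Chebyshev's sum inequality for these weights therefore gives
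$$\sum g_k(j)\,i\,(j+2)\ge\frac{3(d+2)}5\sum g_k(j)\,i.$$
Inserting this into (8) yields $d-2\ge\big(4+\frac{23}{20}(1+2\varepsilon)\big)\mathbf E_k[i]$. Divide by $d$. ∎

**Lemma 9.** *For $k\ge3$, we have $\beta_{k+1}/\beta_k\ge1+\delta/(10k+15)$.*

*Proof.* Put $w=k+3/2$ and $v=\mathbf E_k[i/d]$. Then $k+1+\varepsilon=w-\delta/2$ and $k+2-\varepsilon=w+\delta/2$. Dropping the nonnegative quadratic term in (7) gives
$$\frac{\beta_{k+1}}{\beta_k}\ge1+\frac{\delta/2-v\sigma}{w-\delta/2},\qquad\text{where }\ \sigma=\frac w{k+1}+\frac w{w+\delta/2}.$$
For $k\ge3$,
$$\sigma=2+\frac1{2k+2}-\frac\delta{2k+3+\delta}\le2+\frac1{2k+2}-\frac{1-2\varepsilon}{2k+4}\le\frac{81}{40}+\frac\varepsilon5.$$
The last expression is at most $\frac25\big(4+\frac{23}{20}(1+2\varepsilon)\big)$. By Lemma 8, $v\sigma\le2\delta/5$. Hence $\beta_{k+1}/\beta_k\ge1+\delta/(10w)$. ∎

*Proof of Proposition 6.* For $0\le\delta\le1$ and $x>-1$, we have $1+\delta x\ge(1+x)^\delta$. Lemmas 7 and 9 thus give, for $c\ge3$,
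$$\beta_c\ge\varphi_c^{\,\delta}\ge\min(1,\varphi_c),\qquad\text{where }\ \varphi_c=\frac{12}{13}\prod_{k=3}^{c-1}\frac{10k+16}{10k+15}.$$
The sequence $\varphi_c$ is increasing, and
$$\varphi_8=\frac{12\cdot46\cdot56\cdot66\cdot76\cdot86}{13\cdot45\cdot55\cdot65\cdot75\cdot85}=\frac{13334694912}{13332515625}>1.$$
Since $\delta>0$, this proves $\beta_c>1$ for $c\ge8$. The cases $3\le c\le7$ follow from this table.

| $c$ | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|
| lower bound for $\varphi_c$ | 0.923 | 0.943 | 0.960 | 0.975 | 0.988 |
| upper bound for $(1-2^{-c})^2$ | 0.766 | 0.879 | 0.939 | 0.969 | 0.985 |

Finally, (7) gives $\beta_{k+1}/\beta_k\le(k+3/2)/(k+1)$. Hence $\beta_2\ge\frac67\cdot\frac{12}{13}>\frac9{16}$ and $\beta_1\ge\frac45\beta_2>\frac14$. Clearly $\beta_0>0$. ∎

## 6. Proofs of the main results

*Theorem A.* By (6) and Proposition 6,
$$r^2>4^c(1-2^{-c})^2=(2^c-1)^2.$$
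Since $r$ is a positive integer, $r\ge2^c$. ∎

*Theorem B.* Combine (6) with Propositions 5 and 6. ∎

*Corollary C.* Here $s=m+2$, so $c=\lfloor(m-1)/2\rfloor$. The first assertion is Theorem A. For $d\ge3$, the last factor in (3) is at least
$$\frac{(1+2c/3)^{1/12}}{\sqrt{3+3\ln(c+1)}},$$
which exceeds $2$ for all large $c$. This proves case 1. In case 2 we have $c\ge8$, so the rank exceeds $2^c$ by Theorem B. It is divisible by $2^c$ by (1), and is therefore at least $2^{c+1}$. ∎

*Corollary D.* By Xie's theorem, $c=n-2$. Apply Theorem A and (3) with $d=n$. ∎

## 7. Beyond linear factorizations

The same method gives an exponential bound when the two matrices are homogeneous of arbitrary degrees. For a fixed ratio of degrees, it is within a factor $O(s)$ of the size $2^{\lceil s/2\rceil-1}$ predicted by the Buchweitz–Greuel–Schreyer conjecture.

**Theorem E.** *Let $AB=BA=f\cdot I_N$ with $N\ge1$, where the entries of $A$ and $B$ are forms of degrees $d_1$ and $d_2$ respectively, and $1\le d_1\le d_2$. If $e=\lfloor s(f)/4\rfloor\ge1$, then*
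$$N\ge\sqrt{\frac{d_1}d}\cdot\frac{4^e}{3e}.$$

*Proof.* Assume $\Bbbk$ is algebraically closed, and put $m=4e-1$. Choose a linear subspace $\mathbb P^m$ missing the projectivization of $\operatorname{Sing}f$. On it, the periodic endomorphism complex of $(A,B)$ has terms
$$\mathcal F_{2j}=\mathcal O(-jd)^{2N^2},\qquad\mathcal F_{2j+1}=\mathcal O(-jd-d_1)^{N^2}\oplus\mathcal O(-jd-d_2)^{N^2}.$$
Multiplication by $f$ is null-homotopic on the factorization, via $(A,0)$. So is multiplication by $\partial_if$, via $(\partial_iA,\partial_iB)$. These forms have no common zero on $\mathbb P^m$, so $\mathcal F$ is locally contractible. Its bundle $\mathcal Z$ of degree zero cycles therefore has the resolution $\cdots\to\mathcal F_2\to\mathcal F_1\to\mathcal Z\to0$. The identity endomorphism spans a subbundle $\mathcal O\subset\mathcal Z$.

Let $z_1<\dots<z_m$ be the following integers:

- $jd+d_1$ for $0\le j<e$;
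- $jd+d_2$ for $e\le j<2e$;
- $jd$ for $1\le j\le2e$, $j\ne e$.

On $Y=(\mathbb P^1)^m$, take $L=\mathcal O(z_1-1,\dots,z_m-1)$. Dimension shifting gives
$$\prod_lz_l=h^0(L)\le h^0(\rho^*\mathcal Z\otimes L)\le\sum_{l=1}^{m+1}h^{l-1}(\rho^*\mathcal F_l\otimes L).$$

The bundle $L(-x)$ has no cohomology if $x$ is one of the $z_l$. Otherwise its cohomology lies in degree $\#\{l:z_l<x\}$ and has dimension $\prod_l|z_l-x|$. Every summand $\mathcal O(-x)$ of $\mathcal F_l$ has $x\ge z_l$ if $l<2e$, and $x\le z_{l-1}$ if $l>2e$. So only $l=2e$ contributes to the sum, and
$$2N^2\ge\prod_l\frac{z_l}{|z_l-ed|}=\binom{2e}e\prod_{j=0}^{e-1}\frac{jd+d_1}{jd+d_2}\prod_{j=0}^{e-1}\frac{(e+j)d+d_2}{jd+d_2}.$$

The first product on the right is at least $d_1/(ed)$, since $(j+1)d+d_1\ge jd+d_2$. The second is at least $\binom{2e}e$, since $d_2\le d$. Using $\binom{2e}e\ge4^e/(2\sqrt e)$, we get $N^2\ge(d_1/d)\,16^e/(8e^2)$, which implies the claim. ∎

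## References

[Be] A. Beauville, *An introduction to Ulrich bundles*, Eur. J. Math. 4 (2018), 26–36.

[BES] M. Bläser, D. Eisenbud, F.-O. Schreyer, *Ulrich complexity*, Differential Geom. Appl. 55 (2017), 128–145.

[BGS] R.-O. Buchweitz, G.-M. Greuel, F.-O. Schreyer, *Cohen–Macaulay modules on hypersurface singularities II*, Invent. Math. 88 (1987), 165–182.

[DRV] A. Dhillon, B. Ramanathan, J. Visscher, *A K-theory obstruction to ranks of Ulrich bundles*, arXiv:2612.10140.

[EE] D. Eisenbud, D. Erman, *Categorified duality in Boij–Söderberg theory and invariants of free complexes*, J. Eur. Math. Soc. 19 (2017).

[Ei] D. Eisenbud, *Homological algebra on a complete intersection, with an application to group representations*, Trans. Amer. Math. Soc. 260 (1980), 35–64.

[Er] D. Erman, *Matrix factorizations of generic polynomials*, arXiv:2112.08864.

[ES] D. Eisenbud, F.-O. Schreyer, *Betti numbers of graded modules and cohomology of vector bundles*, J. Amer. Math. Soc. 22 (2009), 859–888.

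[KSV] A. R. Kustin, J. Striuli, A. Vraciu, *Exact pairs of homogeneous zero divisors*, arXiv preprint, April 2013.

[LRT] A. F. Lopez, D. Raychaudhury, Y. Takahashi, *A linear lower bound on the Ulrich complexity of hypersurfaces*, arXiv:2607.03944.

[MRR] N. Mohan Kumar, A. P. Rao, G. V. Ravindra, *Arithmetically Cohen–Macaulay bundles on hypersurfaces*, Comment. Math. Helv. 82 (2007).

[RT] G. V. Ravindra, A. Tripathi, *Rank 3 ACM bundles on general hypersurfaces in $\mathbb P^5$*, Adv. Math. 355 (2019), 106780.

[X] Y. Xie, *Dimensions of permanental varieties in arbitrary size*, arXiv:2609.27320.
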